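\documentclass{amsart}

\usepackage{amssymb, amsmath}
\usepackage{enumerate}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{facts}[theorem]{Facts}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}

\begin{document}

\title{Weak versus strong domination of random sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gaussian sums in a Banach space can be compared by testing them against functionals. Without finite cotype this principle does not pass to Rademacher sums. Oleszkiewicz asked whether these obey a principle of their own: does domination of all one-dimensional tails imply domination of the tails of the norm? We prove that it does, in every Banach space and with universal constants. The dominated vector may be arbitrary, and the Rademacher variables may be replaced by any independent symmetric variables with log-concave tails. For identically distributed coefficients we show that, up to equivalence, log-concavity of the tails is also necessary.
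\end{abstract}

\maketitle

\section{Introduction}

Gaussian sums in a real Banach space $X$ owe much of their usefulness to covariance domination:
\begin{equation}\label{eq:cov}
\sum_{j=1}^M \lb y_j,x^*\rb^2\leq \sum_{i=1}^N \lb x_i,x^*\rb^2 \ \text{ for all } x^*\in X^*
\quad\Longrightarrow\quad
\E\Big\|\sum_{j=1}^M \g_j y_j\Big\|\leq \E\Big\|\sum_{i=1}^N \g_i x_i\Big\|.
\end{equation}
This principle reduces vector-valued estimates to scalar ones, and it underlies the use of Gaussian sums and $\g$-bounded families in place of square functions (see \cite[Chapters 6 and 9]{HNVW}). If $X$ has finite cotype, then Gaussian and Rademacher sums are equivalent, and \eqref{eq:cov} holds up to a constant for a Rademacher sequence $(r_i)$ as well. Kwapie\'n, Veraar and Weis \cite{KVW} showed that finite cotype is the exact limit of this transfer for families of operators. On every other space there is a $\g$-bounded family which is not $R$-bounded, and in lattices without finite cotype square functions do not describe $R$-boundedness either.

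In a general Banach space, Rademacher sums therefore need a comparison principle of their own. It cannot be \eqref{eq:cov}: by the central limit theorem, the Rademacher version of \eqref{eq:cov} would bound Gaussian sums by Rademacher sums, and this forces finite cotype. Oleszkiewicz asked whether it is enough to compare all one-dimensional \emph{tails} of two Rademacher sums (see \cite{La09} and \cite{BM}).

Such an implication from weak to strong tail domination holds when the dominating sum admits a two-sided chaining bound. This covers Gaussian coefficients, and coefficients whose moments grow regularly from above and from below (see \cite{La09}, \cite{LaTk} and \cite{Ta94}), but it excludes bounded ones. Lata{\l}a \cite{La09} related the question to the Bernoulli conjecture, which was later proved by Bednorz and Lata{\l}a \cite{BL}. However, weak domination gives information only on the subspace
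\begin{equation}\label{eq:V}
V=\{(\lb x_i,x^*\rb)_{i=1}^N : x^*\in X^*\}\subseteq\R^N,
\end{equation}
and the decomposition of \cite{BL} need not stay inside $V$. It settles the question when $V=\R^N$, that is, for linearly independent $x_i$. We refer to Bednorz and Martynek \cite{BM} for this and other partial results. As far as we know, the general case has remained open.

Our main result needs only a comparison of Laplace transforms. It applies to all coefficients with log-concave tails (Definition \ref{def:lc}), among them Rademacher, Gaussian and exponential variables.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ with the following property. Let $X$ be a real Banach space and let $S=\sum_{i=1}^N\xi_i x_i$, where $x_i\in X$ and the $\xi_i$ are independent symmetric random variables with log-concave tails. Let $Z$ be any $X$-valued random variable such that
\begin{equation}\label{eq:laplace}
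\E e^{\lb Z,x^*\rb}\leq \E e^{\lb S,x^*\rb},\qquad x^*\in X^*.
\end{equation}
Then the following assertions hold:
\begin{enumerate}[(i)]
\item $\E f(Z)\leq \E f(CS)$ for every continuous convex function $f:X\to\R$.
\item $\P(\|Z\|>Cs)\leq C\,\P(\|S\|>s)$ for every $s>0$.
\end{enumerate}
\end{theorem}

This answers the question of Oleszkiewicz, also for infinite series (see Remark \ref{rem:series}).

\begin{corollary}\label{cor:ole}
Let $S$ be as in Theorem \ref{thm:main}, let $Z$ be an $X$-valued random variable and let $K\geq1$. If
\[\P(|\lb Z,x^*\rb|>Ks)\leq K\,\P(|\lb S,x^*\rb|>s),\qquad x^*\in X^*,\ s>0,\]
then $\P(\|Z\|>CK^2s)\leq C\,\P(\|S\|>s)$ for all $s>0$.
\end{corollary}

It also shows which function has to replace the square in \eqref{eq:cov}.

\begin{corollary}\label{cor:phi}
Let $\varphi(s)=\min\{s^2,|s|\}$. In every real Banach space,
\[
\sum_{j=1}^M \varphi(\lb y_j,x^*\rb)\leq \sum_{i=1}^N \varphi(\lb x_i,x^*\rb) \ \text{ for all } x^*\in X^*
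\quad\Longrightarrow\quad
\E\Big\|\sum_{j=1}^M r_j y_j\Big\|\leq 3C\,\E\Big\|\sum_{i=1}^N r_i x_i\Big\|.
\]
\end{corollary}

In Section \ref{sec:converse} we determine all distributions for which weak domination implies strong domination.

\begin{theorem}\label{thm:converse}
Let $(\xi_i)_{i\geq1}$ be independent copies of a symmetric random variable with $0<\E|\xi_1|<\infty$. The following are equivalent:
\begin{enumerate}[(i)]
\item There is a constant $K$ such that $\E\|Z\|\leq K\,\E\|S\|$ whenever $S=\sum_{i=1}^N\xi_ix_i$ and $Z$ take values in a Banach space $X$ and $\P(|\lb Z,x^*\rb|>s)\leq \P(|\lb S,x^*\rb|>s)$ for all $x^*\in X^*$ and $s>0$.
\item There are a constant $\alpha$ and a symmetric random variable $\eta$ with log-concave tails such that
$\P(|\eta|>s)\leq \P(1+|\xi_1|>s)\leq\P(\alpha|\eta|>s)$ for all $s>0$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} is derived from a two-sided formula for $\E\max_{t\in T}\sum_i \xi_it_i$ (Theorem \ref{thm:formula}). In this formula a random point of $T$ is approximated by a martingale. Conditional expectations never leave the span of $T$, and this removes the difficulty with the subspace \eqref{eq:V}. The theorem of Bednorz and Lata{\l}a is used only to choose the filtration. The main task is to reveal the binary digits of its $\ell^1$-part at the right moments, and for this we use the spread sets of Section \ref{sec:spread}.

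Several ingredients come from elsewhere. Chaining with information in place of cardinality appears in \cite{AAV}, and related rate-distortion formulas for Gaussian and Bernoulli processes appear in \cite{Liu} and \cite{LZ}. Spread sets go back to \cite{ALWZ}, and Park and Pham \cite{PP} applied this circle of ideas to suprema of positive processes. Further credits are given where the arguments occur.

\section{Preliminaries}

All Banach spaces are real and all vector-valued random variables are strongly measurable. We write $A\lesssim B$ if $A\leq CB$ with a universal constant $C$. The Shannon entropy, with natural logarithms, of a finitely valued random variable or of a finite $\sigma$-algebra is denoted by $H(\cdot)$.

\begin{definition}\label{def:lc}
A symmetric random variable $\eta$ has \emph{log-concave tails} if $s\mapsto-\log\P(|\eta|\geq s)$ is a convex function from $[0,\infty)$ to $[0,\infty]$.
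\end{definition}

Until the end of Section \ref{sec:proof}, $\xi=(\xi_1,\ldots,\xi_N)$ has independent symmetric coordinates with log-concave tails. After discarding zero coordinates and rescaling the others we may assume that $\E|\xi_i|=1$. Put
\[\Lambda_i(s)=\log\E e^{s\xi_i},\qquad \Lambda(\theta)=\sum_{i=1}^N\Lambda_i(\theta_i),\qquad s\in\R,\ \theta\in\R^N.\]
These functions are even and convex, with values in $[0,\infty]$.

\begin{lemma}\label{lem:onedim}
The following estimates hold.
\begin{enumerate}[(i)]
\item $\Lambda_i(s)\geq |s|-1$ for all $s$, and $\Lambda_i(s)\lesssim s^2$ for $|s|\leq1/4$.
\item If $\theta,y\geq1$ and $\Lambda_i(\theta)>\theta y$, then $\P(|\xi_i|\geq y/32)\geq e^{-\theta y/16}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi(s)=-\log\P(|\xi_i|\geq s)$. Then $\psi(s)/s$ is nondecreasing.

(i): Jensen's inequality gives $\Lambda_i(s)\geq\log\cosh s\geq|s|-1$. Since $\psi(3)\geq1$, we have $\P(|\xi_i|\geq s)\leq e^{1-s/3}$, and so $\E\cosh(\xi_i/4)\lesssim1$. For $|s|\leq1/4$ it remains to use $\cosh(s\xi_i)-1\leq16s^2\cosh(\xi_i/4)$.

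(ii): If the conclusion fails, then $\psi(s)\geq2\theta s$ for $s\geq y/32$. This gives the contradiction
\[\E e^{\theta|\xi_i|}=1+\int_0^\infty\theta e^{\theta s-\psi(s)}\,ds\leq e^{\theta y/32}+1\leq e^{\theta y}.\qedhere\]
\end{proof}

We say that a random vector $\zeta$ in $\R^N$ is \emph{dominated on the subspace} $V\subseteq\R^N$ if $\E e^{\lb\zeta,v\rb}\leq e^{\Lambda(v)}$ for all $v\in V$. Since $\Lambda$ vanishes to second order at the origin, $\lb\zeta,v\rb$ then has mean zero and finite moments for $v\in V$.

\begin{lemma}\label{lem:entropy}
Let $\zeta$ be dominated on $V$ and let $\theta$ be a random vector with finitely many values, all in $V$, which may depend on $\zeta$. Then $\E\lb\zeta,\theta\rb\leq H(\theta)+\E\Lambda(\theta)$.
\end{lemma}

\begin{proof}
We may assume that $\E\Lambda(\theta)<\infty$. With $p(v)=\P(\theta=v)$, Jensen's inequality gives
\[\E\big[\lb\zeta,\theta\rb-\Lambda(\theta)+\log p(\theta)\big]\leq\log\sum_{v}p(v)\,\E e^{\lb\zeta,v\rb-\Lambda(v)}\leq0.\qedhere\]
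\end{proof}

The next lemma is a version, for general distributions, of Talagrand's comparison for chopping maps (see \cite[Chapter 5]{Ta14}).

\begin{lemma}\label{lem:chop}
Let $\eta_1,\ldots,\eta_N$ be independent integrable random variables. Let $\Phi_1,\ldots,\Phi_N$ be independent random step functions on $\R$ such that $\Phi_i(u)$ has the law of $\eta_i$ for almost every $u$. Then for every nonempty finite set $B\subseteq\R^N$,
\[\E\max_{b\in B}\sum_{i=1}^N\int_0^{b_i}\Phi_i(u)\,du\leq\E\max_{b\in B}\sum_{i=1}^Nb_i\eta_i.\]
\end{lemma}

\begin{proof}
Take the $\eta_i$ independent of the $\Phi_i$, and replace $\Phi_i$ by the constant function $\eta_i$, one index at a time. Condition on the other coordinates and call their contribution $g(b)$. Let $[\alpha,\beta]$ be the convex hull of $\{b_i:b\in B\}$, and let $G$ be the least concave function on $[\alpha,\beta]$ with $G(b_i)\geq g(b)$ for all $b\in B$. Then
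\[\max_{b\in B}\Big(\int_0^{b_i}\Phi_i(u)\,du+g(b)\Big)\leq\int_0^\alpha\Phi_i(u)\,du+G(\alpha)+\int_\alpha^\beta(\Phi_i(u)+G'(u))_+\,du.\]
For a constant function $\Phi_i$ this is an equality, because $G'$ is nonincreasing. The expectation of the right-hand side does not change when $\Phi_i$ is replaced by $\eta_i$.
\end{proof}

The deep input is the Bernoulli theorem \cite[Theorem 1.1]{BL}. We state it with the Gaussian part expressed by means of Talagrand's majorizing measure theorem (see \cite[Chapter 2]{Ta14}). Distances are Euclidean.

\begin{theorem}[Bednorz--Lata{\l}a, Talagrand]\label{thm:BL}
There is a universal constant $C_0\geq1$ with the following property. For every finite set $T\subseteq\R^N$ containing $0$ there are a map $g:T\to\R^N$ and sets $\{0\}=G_0\subseteq G_1\subseteq\cdots\subseteq\R^N$ with $|G_m|\leq2^{2^m}$ such that
\[\|t-g(t)\|_1+\sum_{m\geq0}2^{m/2}\operatorname{dist}(g(t),G_m)\leq C_0\,\E\max_{t'\in T}\sum_{i=1}^Nr_it'_i,\qquad t\in T.\]
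\end{theorem}

\begin{facts}\label{facts}
We will also use three standard inequalities.
\begin{enumerate}[(i)]
\item (L\'evy) Let $Y_1,\ldots,Y_m$ be independent and symmetric with sum $Y$. Each of $\max_k|Y_k|$ and $\max_k|Y_1+\cdots+Y_k|$ exceeds $s$ with probability at most $2\P(|Y|>s)$.
\item (Contraction) If $|\alpha_i|\leq1$, then $\P(\|\sum\alpha_ir_ix_i\|>s)\leq2\P(\|\sum r_ix_i\|>s)$, and for $p\geq 1$ one has $\E\|\sum\alpha_ir_ix_i\|^p\leq\E\|\sum r_ix_i\|^p$.
\item Every sum $S$ as in Theorem \ref{thm:main} satisfies $(\E\|S\|^2)^{1/2}\lesssim\E\|S\|$. By the Paley--Zygmund inequality, $\P(\|S\|>\frac12\E\|S\|)>c_0$ if $S\neq0$, where $c_0>0$ is universal.
\end{enumerate}
\end{facts}
The first two are \cite[Proposition 2.3 and Theorem 4.4]{LT}, and the third follows from \cite{La96}.

\section{Spread random sets}\label{sec:spread}

Let $I$ be a finite set. A \emph{cost} is a function $c:I\to[0,\infty)$, and we write $c(B)=\sum_{\om\in B}c(\om)$ for $B\subseteq I$. The probability spaces in this section are finite, and all their points have positive mass.

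\begin{definition}
A random set $U\subseteq I$ is \emph{$c$-spread given} a $\sigma$-algebra $\G$ if $\P(B\subseteq U\,|\,\G)\leq e^{-c(B)}$ for all $B\subseteq I$. If $\G$ is trivial, we simply call $U$ \emph{$c$-spread}.
\end{definition}

This property passes to random subsets of $U$. Every random set becomes spread after the removal of a suitable core, as in \cite{ALWZ} and \cite{KZ}. We need to know how much entropy this takes.

\begin{lemma}\label{lem:peel}
Let $U\subseteq I$ be a random set, $\G$ a $\sigma$-algebra and $c$ a cost. There are a $\sigma$-algebra $\G'\supseteq\G$ and a $\G'$-measurable random set $R\subseteq U\cap\{c>0\}$ such that $U\setminus R$ is $c$-spread given $\G'$ and
\[H(\G')-H(\G)\leq\E\big[c(R)+|R|\big].\]
\end{lemma}

\begin{proof}
Working on each atom separately, we may assume that $\G$ is trivial. Let $\Omega_1$ be the whole space. As long as $\Omega_j\neq\emptyset$, choose a set $B_j\subseteq I$ which maximizes $e^{c(B)}\P(B\subseteq U\,|\,\Omega_j)$. Removing elements of cost zero does not decrease this quantity, so we may take $B_j\subseteq\{c>0\}$. Put
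\[D_j=\Omega_j\cap\{B_j\subseteq U\},\qquad\Omega_{j+1}=\Omega_j\setminus D_j.\]
Comparison with $B=\emptyset$ gives $\P(D_j)\geq e^{-c(B_j)}\P(\Omega_j)>0$. The procedure thus ends with a partition $D_1,\ldots,D_J$. Let it generate $\G'$, and let $R=B_j$ on $D_j$. If $B\cap B_j=\emptyset$, then comparison with $B\cup B_j$ gives $\P(B\subseteq U\,|\,D_j)\leq e^{-c(B)}$. Hence $U\setminus R$ is $c$-spread given $\G'$.

With $p_j=\P(\Omega_j)$ and $p_{J+1}=0$, summation by parts yields
\[H(\G')-\E c(R)\leq\sum_{j=1}^J(p_j-p_{j+1})\log\frac1{p_j}=\sum_{j<J}p_{j+1}\log\frac{p_j}{p_{j+1}}\leq\sum_{j<J}\P(D_j).\]
The last sum is at most $\E|R|$, since $B_j=\emptyset$ can only happen for $j=J$.
\end{proof}

Let $\nu_c$ be the law of a random set which contains the points $\om\in I$ independently, with probability $e^{-c(\om)/8}$ if $c(\om)\geq4$ and with probability $1$ otherwise. The following weighted spread lemma is proved by the resampling method of Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ}.

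\begin{lemma}\label{lem:spread}
Every $c$-spread random set $Q$ can be coupled with a random set $W$ of law $\nu_c$ in such a way that $\E c(Q\cap W)\geq\frac12\E c(Q)$.
\end{lemma}

\begin{proof}
Let $c'=c\,\mathbf 1_{\{c\geq4\}}$. Take $W$ independent of $Q$ and put $O=Q\cup W$. Given $(Q,W)$, sample $Q'$ from the conditional law of $Q$ given $O$. Then $Q'$ has the law of $Q$, and $Q'\subseteq O$. We show that $(Q',W)$ is the required coupling.

For $B\subseteq o\subseteq I$ we have $\P(B\cup W=o)=e^{c'(B)/8}\nu_c(o)$. Therefore
\[\P(Q=B,\,Q'=B')\leq\P(Q=B)\,e^{c'(B)/8}\,\pi(B'),\qquad\pi(B')=\sum_o\nu_c(o)\P(Q=B'\,|\,O=o),\]
where $o$ runs over the values of $O$. Note that $\sum_{B'}\pi(B')\leq1$. For fixed $B'$, the spread condition gives
\[\E e^{c'(Q\cap B')/2}\leq\sum_{B\subseteq B'\cap\{c\geq4\}}e^{c(B)/2}\,\P(B\subseteq Q)\leq\prod_{\om\in B'\cap\{c\geq4\}}(1+e^{-c(\om)/2})\leq e^{c'(B')/8}.\]
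Together these estimates show that
\[\E\exp\big(\tfrac12c'(Q\cap Q')-\tfrac18c'(Q)-\tfrac18c'(Q')\big)\leq1.\]
By Jensen's inequality, $\E c'(Q\cap Q')\leq\frac12\E c'(Q)$. Since $Q'\setminus W\subseteq Q\cap Q'\cap\{c\geq4\}$, it follows that $\E c(Q'\setminus W)\leq\frac12\E c(Q')$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $T\subseteq\R^N$ be finite and nonempty, and put $b(T)=\E\max_{t\in T}\lb\xi,t\rb$. Given a probability measure $\mu$ on $T$, we regard $t$ as a random vector on $(T,\mu)$. A filtration $(\F_n)_{n\in\Z}$ on this space is \emph{admissible} if $\F_n$ is trivial for all small $n$ and $t$ is $\F_n$-measurable for all large $n$. Null sets are ignored. Define
\[\Gamma(T)=\sup_\mu\ \inf_{(\F_n)}\ \sum_{n\in\Z}2^{-n}\big[H(\F_n)+\E\Lambda(2^nd_n)\big],\qquad d_n=\E(t\,|\,\F_n)-\E(t\,|\,\F_{n-1}),\]
where the infimum is over all admissible filtrations.

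If $T\subseteq V$ and $\zeta$ is dominated on $V$, then
\begin{equation}\label{eq:upper}
\E\max_{t\in T}\lb\zeta,t\rb\leq\Gamma(T).
\end{equation}
To see this, let $\tau=\tau(\zeta)\in T$ be a maximizer and let $\mu$ be its law. For any admissible filtration, $\tau=\E\tau+\sum_nd_n(\tau)$, and \emph{all terms of this sum lie in $V$}. Now $\E\lb\zeta,\E\tau\rb=0$, and \eqref{eq:upper} follows from Lemma \ref{lem:entropy} with $\theta=2^nd_n(\tau)$.

\begin{theorem}\label{thm:formula}
For every nonempty finite set $T\subseteq\R^N$ one has $b(T)\leq\Gamma(T)\lesssim b(T)$.
\end{theorem}

In particular, the norms which define $R$-boundedness and $\g$-boundedness are given in every Banach space by the same formula, with $\Lambda_i(s)=\log\cosh s$ in the first case and a multiple of $s^2$ in the second.

The first inequality is \eqref{eq:upper} with $\zeta=\xi$. For the second, note that $b$ and $\Gamma$ are translation invariant, vanish on singletons, and are doubled when $T$ is doubled. We may therefore assume that
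\begin{equation}\label{eq:norm}
0\in T,\qquad\tfrac12<C_0\,b(T)\leq1,
\end{equation}
and we have to show that $\Gamma(T)\lesssim1$. We first rewrite Theorem \ref{thm:BL}, splitting the increments of a chain according to their size as in \cite{Ta14}.

\begin{lemma}\label{lem:decomp}
Assume \eqref{eq:norm}. There are an integer $K\geq1$ and maps $a:T\to2^{-K}\Z^N$ and $u_1,\ldots,u_K:T\to\R^N$ such that $t=a(t)+\sum_{n=1}^Ku_n(t)$ and the following hold:
\begin{enumerate}[(i)]
\item $\|u_n\|_\infty\leq2^{-n}$, and $\sum_n\big(2^{-n}H(u_n)+2^n\E\|u_n\|_2^2\big)\lesssim1$ for every probability measure on $T$.
\item $\max_{t\in T}\|a(t)\|_1\lesssim1$ and $\E\max_{t\in T}\sum_i|a_i(t)\xi_i|\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Jensen's inequality $\E\max_T\sum_ir_it_i\leq b(T)$. Take $g$ and $(G_m)$ from Theorem \ref{thm:BL} and put $\Delta_m=\operatorname{dist}(g,G_m)$. Then $\|t-g\|_1+\sum_m2^{m/2}\Delta_m\leq1$ everywhere on $T$.

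For $n\geq0$ let $m_n=m_n(t)$ be the least $m$ with $\Delta_m\leq2^{m/2-n}$, and let $g_n=g_n(t)$ be a point of $G_{m_n}$ nearest to $g$. Then $g_0=0$. If $m_n=m\geq1$, then $2^{-n}<2^{-(m-1)/2}\Delta_{m-1}$. Summing a geometric series for each $m$ we find
\begin{equation}\label{eq:mn}
\sum_{n\geq0}2^n\|g-g_n\|_2^2\leq\sum_{n\geq0}2^{m_n-n}\leq2+4\sum_{m\geq0}2^{m/2}\Delta_m\leq6.
\end{equation}
The weights $2^{-m-1}2^{-2^m}$, attached to the pairs $(m,y)$ with $y\in G_m$, have sum at most $1$. Hence $H(g_n)\leq\E(m_n+1+2^{m_n})\leq2\E2^{m_n}$ for every probability measure on $T$.

Choose $K$ with $2^K\geq N+\log|T|$. For $1\leq n<K$ let $w_n=g_n-g_{n-1}$, and obtain $u_n$ from $w_n$ by setting to zero all coordinates of modulus greater than $2^{-n}$. Then
\[H(u_n)\leq H(g_n)+H(g_{n-1}),\qquad\|u_n\|_2\leq\|w_n\|_2,\qquad\|w_n-u_n\|_1\leq2^n\|w_n\|_2^2.\]
By \eqref{eq:mn} we also have $\|g-g_{K-1}\|_1^2\leq12N2^{-K}\leq12$. Consequently the vector
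\[t-\sum_{n<K}u_n=(t-g)+(g-g_{K-1})+\sum_{n<K}(w_n-u_n)\]
has $\ell^1$-norm $\lesssim1$. Round its coordinates towards zero to multiples of $2^{-K}$. Call the result $a$ and the error $u_K$. Now (i) and the first part of (ii) follow from \eqref{eq:mn} and the choice of $K$.

Let $\tau=\tau(\xi)$ maximize $\lb\xi,a(t)\rb$. Lemma \ref{lem:entropy} with $\theta=-2^{n-2}u_n(\tau)$, Lemma \ref{lem:onedim}(i), and assertion (i) for the law of $\tau$ give
\[\E\max_{t\in T}\lb\xi,a(t)\rb\leq b(T)+\sum_n\E\lb\xi,-u_n(\tau)\rb\lesssim1.\]
Finally, by symmetrization and Lemma \ref{lem:chop} with $\Phi_i(u)=\operatorname{sign}(u)\xi_i$,
\[\E\max_{t\in T}\sum_i|a_i(t)|(|\xi_i|-1)\leq2\,\E\max_{t\in T}\sum_i|a_i(t)|\xi_i\leq2\,\E\max_{t\in T}\lb\xi,a(t)\rb\lesssim1.\qedhere\]
\end{proof}

We encode $a$ by the set of its binary digits. Choose an integer $k_0\leq0$ with $\|a\|_\infty\leq2^{-k_0}$ on $T$, and let
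\[I=\{(i,k,\sigma):1\leq i\leq N,\ k_0\leq k\leq K,\ \sigma=\pm1\}.\]
We always write $\om=(i,k,\sigma)$ for a point of $I$. For $B\subseteq I$ put $v(B)=\sum_{\om\in B}\sigma2^{-k}e_i$, where $(e_i)$ is the standard basis of $\R^N$. Let $A=A(t)$ consist of those $\om$ for which $2^{-k}$ occurs in the finite binary expansion of $|a_i|$ and $\sigma=\operatorname{sign}a_i$. Thus
\begin{equation}\label{eq:digits}
a=v(A),\qquad\sum_{\om\in A}2^{-k}=\|a\|_1\lesssim1.
\end{equation}

Fix a probability measure $\mu$ on $T$. From now on our probability space is the support of $\mu$. Choose an integer $L\geq1$ such that every point of it has mass greater than $\exp(-2^L)$, and define the costs
\[M_n(\om)=\begin{cases}\min\{\Lambda_i(2^{n-k}),2^L\},&n\geq k,\\0,&n<k.\end{cases}\]
The key lemma bounds the total cost of successive spread subsets of $A$, over all scales at once.

\begin{lemma}\label{lem:key}
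Let $\G_1\subseteq\G_1'\subseteq\G_2\subseteq\cdots\subseteq\G_J\subseteq\G_J'$ be $\sigma$-algebras. Let $c_j=2^{-l_j}M_{n_j}$, where the $(n_j,l_j)$ are distinct pairs of integers with $l_j\geq0$. Let $Q_1,\ldots,Q_J$ be pairwise disjoint random subsets of $A$ such that $Q_j$ is $\G_j'$-measurable and $c_j$-spread given $\G_j$. Then
\[\sum_{j=1}^J2^{-n_j}\E c_j(Q_j)\lesssim1.\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:spread} to $Q_j$ on each atom of $\G_j$. The resulting conditional law of $W$ given $Q_j$ is a $\G_j'$-measurable random probability measure $\kappa_j$ on the subsets of $I$, and $\E(\kappa_j\,|\,\G_j)=\nu_{c_j}$. Given $t$, sample $W_1,\ldots,W_J$ independently with laws $\kappa_1,\ldots,\kappa_J$. Conditioning successively on $\G_J,\ldots,\G_1$ shows that, unconditionally, the $W_j$ are independent with laws $\nu_{c_j}$. Hence the variables
\[\eta_\om=\max_{1\leq j\leq J}2^{-n_j}c_j(\om)\mathbf 1_{\{\om\in W_j\}},\qquad\om\in I,\]
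are independent. Since the $Q_j$ are disjoint,
\begin{equation}\label{eq:eta}
\sum_j2^{-n_j}\E c_j(Q_j)\leq2\sum_j2^{-n_j}\E c_j(Q_j\cap W_j)\leq2\,\E\max_{t\in T}\sum_{\om\in A(t)}\eta_\om.
\end{equation}

Fix $\om=(i,k,\sigma)$ and $y\geq4$, and put $\theta_j=2^{n_j-k}$. The event $\eta_\om>2^{-k}y$ requires that $\om\in W_j$ for some $j$ with $c_j(\om)>\theta_jy$. Suppose that such indices exist. Each of them satisfies $\theta_j\geq1$ and $\Lambda_i(\theta_j)>\theta_jy$. Let $\theta$ be the smallest of these $\theta_j$. For a fixed value of $\theta_j$ the numbers $c_j(\om)$ are distinct terms of a geometric progression with ratio $2$. Therefore, if $y$ exceeds a universal constant $y_0$,
\[\P(\eta_\om>2^{-k}y)\leq\sum_{p,q\geq0}\exp(-2^{p+q}\theta y/8)\leq e^{-\theta y/16}\leq\P(|\xi_i|\geq y/32),\]
where the last step is Lemma \ref{lem:onedim}(ii). Thus $\eta_\om$ is stochastically dominated by $2^{-k}(y_0+32|\xi_i|)$. Let $(\xi_\om)_{\om\in I}$ be independent, with $\xi_\om$ distributed as $\xi_i$. In view of \eqref{eq:digits} and \eqref{eq:eta} it remains to show that
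\begin{equation}\label{eq:chopped}
\E\max_{t\in T}\sum_{\om\in A(t)}2^{-k}|\xi_\om|\lesssim1.
\end{equation}

Fix $\sigma$. Let $\Phi_i=|\xi_{(i,k,\sigma)}|$ on $(2^{-k-1},2^{-k}]$ for $k_0\leq k\leq K$, and let $\Phi_i$ equal a further independent copy of $|\xi_i|$ elsewhere. If $\om\in A$, then $2^{-k}\leq|a_i|$. So the terms in \eqref{eq:chopped} with sign $\sigma$ add up to at most $2\sum_i\int_0^{|a_i(t)|}\Phi_i(u)\,du$. Now \eqref{eq:chopped} follows from Lemmas \ref{lem:chop} and \ref{lem:decomp}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
\emph{Step 1: the filtration.} Put $u_n=0$ for $n\notin\{1,\ldots,K\}$. We construct $\F_n$ together with the set $U_n\subseteq A$ of digits which have not been revealed by time $n$. For $n<k_0$ let $\F_n$ be trivial and $U_n=A$. For $n\geq k_0$ start from
\[\F_{n,L+1}=\F_{n-1}\vee\sigma(u_n),\qquad U_{n,L+1}=U_{n-1}.\]
For $l=L,L-1,\ldots,0$ in turn, apply Lemma \ref{lem:peel} to $U_{n,l+1}$, $\F_{n,l+1}$ and the cost $2^{-l}M_n$. This gives a $\sigma$-algebra $\F_{n,l}$ and a set $R_{n,l}$, and we put $U_{n,l}=U_{n,l+1}\setminus R_{n,l}$. Finally let
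\[\F_n=\F_{n,0},\qquad U_n=U_{n,0},\qquad R_n=\bigcup_{l=0}^LR_{n,l}=U_{n-1}\setminus U_n.\]

For every $n\in\Z$ the set $U_n$ is $M_n$-spread given $\F_n$. By the choice of $L$, an event of conditional probability at most $\exp(-2^L)$ is empty. Hence
\begin{equation}\label{eq:cap}
\om\in U_n\quad\Longrightarrow\quad M_n(\om)<2^L.
\end{equation}
By Lemma \ref{lem:onedim}(i) it follows that $U_n=\emptyset$ for large $n$, so the filtration is admissible. It also follows that
\begin{equation}\label{eq:small}
p_n(\om):=\P(\om\in U_n\,|\,\F_n)\leq\exp(1-2^{n-k}),\qquad n\in\Z,\ \om\in I,
\end{equation}
which is trivial for $n<k$.

We claim that
\begin{equation}\label{eq:charges}
\sum_n2^{-n}\E|R_n|\lesssim1,\qquad\sum_n\sum_{l=0}^{L-1}2^{-n-l}\E M_n(R_{n,l})\lesssim1,\qquad\sum_n2^{-n}\E M_{n-1}(R_n)\lesssim1.
\end{equation}
The first bound follows from \eqref{eq:digits}, because $\om\in R_n$ implies $M_n(\om)>0$ and hence $n\geq k$. The other two are instances of Lemma \ref{lem:key}. Indeed, for $l<L$ the set $R_{n,l}\subseteq U_{n,l+1}$ is $2^{-l-1}M_n$-spread given $\F_{n,l+1}$ and is $\F_{n,l}$-measurable. Likewise $R_n\subseteq U_{n-1}$ is $M_{n-1}$-spread given $\F_{n-1}$ and is $\F_n$-measurable.

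\emph{Step 2: the entropy.} Since $2^{-L}M_n\leq1$, Lemma \ref{lem:peel} gives
\[H(\F_n)-H(\F_{n-1})\leq H(u_n)+2\E|R_n|+\sum_{l=0}^{L-1}2^{-l}\E M_n(R_{n,l}).\]
By \eqref{eq:charges} and Lemma \ref{lem:decomp}(i),
\begin{equation}\label{eq:H}
\sum_n2^{-n}H(\F_n)=2\sum_n2^{-n}\big(H(\F_n)-H(\F_{n-1})\big)\lesssim1.
\end{equation}

\emph{Step 3: the martingale differences.} Write $\E_n=\E(\,\cdot\,|\,\F_n)$. The vector $\sum_{m<n}(v(R_m)+u_m)$ is $\F_{n-1}$-measurable. Therefore $d_n=y_n-\E_{n-1}y_n$, where
\[y_n=v(R_n)+z_n,\qquad z_n=\E_nv(U_n)+\E_n\sum_{m\geq n}u_m.\]
By \eqref{eq:small} and Lemma \ref{lem:decomp}(i), $\|z_n\|_\infty\lesssim2^{-n}$. Fix a universal power of two $\delta\leq1/32$ such that $4\delta2^n\|z_n\|_\infty\leq1/4$. Since $\Lambda$ is even and convex,
\begin{equation}\label{eq:split}
\E\Lambda(\delta2^nd_n)\leq\E\Lambda(2\delta2^ny_n)\leq\E\Lambda\big(4\delta2^nv(R_n)\big)+\E\Lambda(4\delta2^nz_n).
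\end{equation}

Each coordinate of $v(R_n)$ is in modulus at most twice the largest power $2^{-k}$ occurring in it. Hence
\[\Lambda\big(4\delta2^nv(R_n)\big)\leq\sum_{\om\in R_n}\Lambda_i(2^{n-k-2})\lesssim|R_n|+M_{n-1}(R_n).\]
Here we used $\Lambda_i(1/4)\lesssim1$ for $k=n$. For $k<n$ we used that $M_{n-1}(\om)=\Lambda_i(2^{n-1-k})$, which holds by \eqref{eq:cap} since $\om\in U_{n-1}$. So by \eqref{eq:charges}, the first terms on the right of \eqref{eq:split}, weighted by $2^{-n}$, have sum $\lesssim1$.

For the second terms, Lemma \ref{lem:onedim}(i) and the Cauchy--Schwarz inequality give
\[2^{-n}\E\Lambda(4\delta2^nz_n)\lesssim2^n\E\|z_n\|_2^2\lesssim2^n\sum_{\om\in I}2^{|n-k|/2}4^{-k}\,\E p_n(\om)^2+2^n\sum_{m\geq n}2^{(m-n)/2}\E\|u_m\|_2^2.\]
By \eqref{eq:small} we have $\E p_n(\om)^2\leq\exp(1-2^{n-k})\P(\om\in A)$, and the series $\sum_{j\in\Z}2^{j+|j|/2}\exp(1-2^j)$ converges. Summing over $n$ we obtain
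\[\sum_n2^{-n}\E\Lambda(4\delta2^nz_n)\lesssim\E\sum_{\om\in A}2^{-k}+\sum_m2^m\E\|u_m\|_2^2\lesssim1.\]

Together with \eqref{eq:H} this proves $\sum_n2^{-n}[H(\F_n)+\E\Lambda(\delta2^nd_n)]\lesssim1$. A shift of the index removes $\delta$ and multiplies the sum by $1/\delta$. As $\mu$ was arbitrary, $\Gamma(T)\lesssim1$.
\end{proof}

Both assertions of Theorem \ref{thm:main} now follow by passing to independent copies. For convex functions this device is used by van Handel \cite{vH}, following Liu \cite{Liu}. For tails it is used by Asmar and Montgomery-Smith \cite{AMS}; see also \cite{La09}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $x^*$ vanishes on $X_0=\operatorname{span}\{x_1,\ldots,x_N\}$, then \eqref{eq:laplace}, applied to $\pm x^*$, gives $\lb Z,x^*\rb=0$ almost surely. As $Z$ is separably valued, $Z\in X_0$ almost surely. We can thus write $Z=\sum_i\zeta_ix_i$, and \eqref{eq:laplace} says that $\zeta$ is dominated on the subspace $V$ of \eqref{eq:V}. By \eqref{eq:upper} and Theorem \ref{thm:formula} there is a universal constant $C_1$ such that
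\begin{equation}\label{eq:compare}
\E\max_{t\in T}\lb\zeta,t\rb\leq C_1\E\max_{t\in T}\lb\xi,t\rb\quad\text{for all nonempty finite }T\subseteq V.
\end{equation}
The same holds for $m$ independent copies $\zeta^1,\ldots,\zeta^m$ and $\xi^1,\ldots,\xi^m$ and for subsets of $V^m$, because Laplace transforms multiply.

(i): By monotone convergence it suffices to show that $\E F(\zeta)\leq\E F(C_1\xi)$ for functions of the form $F(z)=\max_{t\in T}(\lb z,t\rb+\beta(t))$, where $T\subseteq V$ is finite and $\beta:T\to\R$. Let $\tau^j=\tau(\zeta^j)$ be a maximizer at $z=\zeta^j$ and put $\bar\beta=\E\beta(\tau^1)$. For $\eps>0$ let
\[T_m=\Big\{(t^1,\ldots,t^m)\in T^m:\sum_{j=1}^m\beta(t^j)\geq m(\bar\beta-\eps)\Big\}.\]
This set is nonempty, and it contains $(\tau^1,\ldots,\tau^m)$ with probability tending to $1$. By the Cauchy--Schwarz inequality the exceptional event contributes $o(m)$ to the first estimate below. Hence
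\[m\,\E\lb\zeta^1,\tau^1\rb-o(m)\leq\E\max_{T_m}\sum_j\lb\zeta^j,t^j\rb\leq\E\max_{T_m}\sum_j\lb C_1\xi^j,t^j\rb\leq m\big(\E F(C_1\xi)-\bar\beta+\eps\big).\]
Dividing by $m$ and letting $m\to\infty$ and $\eps\to0$ gives (i) with $C=C_1$. Since $S$ is symmetric, (i) then holds for all larger constants as well.

(ii): Let $p=\P(\|S\|>s)$. We may assume that $p\leq c_0$. Let $m\geq1$ be an integer with $mp\leq c_0$, and view $m$ independent copies of $Z$ and of $S$ as random variables in $\ell^\infty_m(X)$. Since $\P(\max_j\|S_j\|>s)\leq c_0$, Facts \ref{facts}(iii) gives $\E\max_j\|S_j\|\leq2s$. By (i) and Markov's inequality, $\P(\max_j\|Z_j\|>4C_1s)\leq1/2$. By independence, $m\,\P(\|Z\|>4C_1s)\leq\log2$. Now take $m=\lfloor c_0/p\rfloor$, or let $m\to\infty$ if $p=0$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:ole} and \ref{cor:phi}]
In Corollary \ref{cor:ole} we have $\E\lb Z,x^*\rb^{2j}\leq K^{2j+1}\E\lb S,x^*\rb^{2j}$ for $j\geq1$. If $r$ is a Rademacher variable independent of $Z$, then expanding the exponential shows that $rZ/K^2$ satisfies \eqref{eq:laplace}. For Corollary \ref{cor:phi}, the inequalities $\log\cosh s\leq\varphi(s)\leq\log\cosh3s$ give \eqref{eq:laplace} with $Z=\sum_jr_jy_j$ and $S=3\sum_ir_ix_i$.
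\end{proof}

\begin{remark}\label{rem:series}
Theorem \ref{thm:main}(ii) and Corollary \ref{cor:ole} extend to almost surely convergent series $S=\sum_{i\geq1}\xi_ix_i$. Using the first $J$ terms of a norming sequence, we may assume that $X=\ell^\infty_J$. By Facts \ref{facts}(iii) the partial sums are bounded in $L^2$, so $\eps_N=(\sum_{i>N}\|x_i\|_2^2)^{1/2}$ tends to $0$. Let $\eta\in\R^J$ be independent of $(\xi_i)$ and have independent coordinates with density $\frac12e^{-|s|}$. The quantity $\log\E e^{\lambda\lb\eta,\theta\rb}$ is at least $\lambda^2\|\theta\|_2^2$, and it is infinite if $\lambda\|\theta\|_2\geq\sqrt J$. By Lemma \ref{lem:onedim}(i) it dominates $\sum_{i>N}\Lambda_i(\lb x_i,\theta\rb)$ when $\lambda=\lambda_N$ is a large universal multiple of $\eps_N\sqrt J$. So the theorem applies to the finite sums $\sum_{i\leq N}\xi_ix_i+\lambda_N\eta$, and we can let $N\to\infty$.
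\end{remark}

\section{Domination versus log-concavity}\label{sec:converse}

In this section $(\xi_i)_{i\geq1}$ is as in Theorem \ref{thm:converse}. Let $\xi^*$ be the decreasing rearrangement of $|\xi_1|$ and put $q(p)=\xi^*(e^{-p})$, so that $\P(|\xi_1|\geq q(p))\geq e^{-p}$. We first extract a one-dimensional consequence of the domination principle.

\begin{lemma}\label{lem:test}
Assume that assertion (i) of Theorem \ref{thm:converse} holds with constant $K$. Let $h,y>0$ and $0<\rho\leq1$ be such that $\P(|\xi_1|\geq y)>0$ and
\begin{equation}\label{eq:test}
1+\rho(\cosh h\theta-1)\leq\E\cosh(\theta\min\{|\xi_1|,y\}),\qquad\theta\geq0.
\end{equation}
Then $h\rho\leq24K\int_0^\rho\xi^*(u)\,du$.
\end{lemma}

\begin{proof}
Let $\pi=\P(|\xi_1|\geq y)$. Let $\zeta_1,\ldots,\zeta_N$ be independent, equal to $\pm h$ with probability $\rho/2$ each and to $0$ otherwise. For $t\in\R^N$ put $Y=\sum_it_i\operatorname{sign}(\xi_i)\min\{|\xi_i|,y\}$. We claim that
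\begin{equation}\label{eq:thin}
\P(|\lb\zeta,t\rb|>6s)\leq\frac{12}\pi\P(|Y|>s)\leq\frac{24}\pi\P\Big(\Big|\sum_it_i\xi_i\Big|>s\Big),\qquad s>0.
\end{equation}
The second inequality is Facts \ref{facts}(ii). The first is trivial if $s<y\|t\|_\infty$, since then $\P(|Y|>s)\geq\pi/2$ by Facts \ref{facts}(i). It is also trivial if $2\P(|Y|>s)>1/e$.

In the remaining case let $p\geq1$ satisfy $2\P(|Y|>s)\leq e^{-p}$. The summands of $Y$ are bounded by $s$. Stopping the partial sums when their modulus first exceeds $2js$ and applying Facts \ref{facts}(i) to the remaining terms, we get by induction that their maximal modulus exceeds $2js$ with probability at most $e^{-jp}$. For $\theta=p/(4s)$ this gives $\E e^{\theta|Y|}\leq\sum_{j\geq0}e^{(j+1)p/2-jp}\leq3e^{p/2}$. By \eqref{eq:test},
\[\P(|\lb\zeta,t\rb|>6s)\leq2e^{-6\theta s}\E e^{\theta Y}\leq6e^{-p}.\]
Taking $p$ as large as possible proves \eqref{eq:thin}.

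Let $m=\lceil24/\pi\rceil$. Let $S$ be an $m\times N$ matrix of independent copies of $\xi_1$, with rows $S^j$. Let $Z_0$ have $\zeta$ in one row, chosen uniformly and independently, and zeros elsewhere. For a matrix $t$ with rows $t^j$, \eqref{eq:thin}, independence and Facts \ref{facts}(i) give
\[\P(|\lb Z_0,t\rb|>6s)\leq\min\Big\{1,\sum_j\P(|\lb S^j,t^j\rb|>s)\Big\}\leq2\P\big(\max_j|\lb S^j,t^j\rb|>s\big)\leq4\P(|\lb S,t\rb|>s).\]
So the assumption applies to $Z_0/6$ multiplied by the indicator of an independent event of probability $1/4$. It yields $\E\|Z_0\|\leq24K\,\E\|S\|$ for every norm on the matrices.

Choose as the norm the maximum over the rows of $1/N$ times the sum of the $\lceil\rho N\rceil$ largest moduli in the row. With $u=\xi^*(\rho)$,
\[\|S\|\leq\frac{\lceil\rho N\rceil}Nu+\max_{j\leq m}\frac1N\sum_{i=1}^N(|S^j_i|-u)_+.\]
Let $N\to\infty$ with $m$ fixed. By the law of large numbers $\E\|Z_0\|\to h\rho$, and the right-hand side tends in $L^1$ to $\rho u+\E(|\xi_1|-u)_+=\int_0^\rho\xi^*$.
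\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
(ii) $\Rightarrow$ (i): Let $(\eta_i)$ be independent copies of $\eta$, coupled so that $|\eta_i|\leq1+|\xi_i|\leq\alpha|\eta_i|$, and put $S'=\alpha\sum_i\eta_ix_i$. By Facts \ref{facts}(ii) the even moments of $\lb Z,x^*\rb$ are bounded by those of $\lb S',x^*\rb$. Apply Theorem \ref{thm:main} to $rZ$, where $r$ is an independent sign, and then use contraction and Jensen's inequality:
\[\E\|Z\|\leq C\,\E\|S'\|\leq C\alpha\Big(\E\Big\|\sum_ir_ix_i\Big\|+\E\|S\|\Big)\leq C\alpha\Big(\frac1{\E|\xi_1|}+1\Big)\E\|S\|.\]

(i) $\Rightarrow$ (ii): We first show that $\kappa=\sup_{P\geq1}q(P)/P$ is finite. Suppose it is not, and let $h>0$ and $0<\rho\leq1$ satisfy $2\rho h^2<\E\xi_1^2\leq\infty$. Choose $P$ such that $y=q(P)\geq h(P+2)$ and $\E\min\{|\xi_1|,y\}^2\geq2\rho h^2$. Then \eqref{eq:test} holds. Indeed, for $h\theta\leq1$ the number $1+\rho h^2\theta^2$ lies between its two sides, and for $h\theta>1$ its right-hand side is at least $\frac12e^{y\theta-P}\geq e^{h\theta}$. Lemma \ref{lem:test} with $\rho=1$ now shows that $\E\xi_1^2<\infty$. For general $\rho$, the lemma and the Cauchy--Schwarz inequality give $\E\xi_1^2\leq2(24K)^2\int_0^\rho(\xi^*)^2$. This is false for small $\rho$, so $\kappa<\infty$.

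Next fix $p_0\geq1$ with $q(p_0)>0$ and put $\sigma^2=\E\min\{|\xi_1|,q(p_0)\}^2$. Choose $0<\delta\leq1/8$ such that $\delta^2\kappa^2p^2e^{-p/2}\leq\sigma^2$ for all $p\geq1$. For $P\geq p\geq p_0$ we verify \eqref{eq:test} with
\[y=q(P),\qquad\rho=e^{-p},\qquad h=\delta yp/P\leq\delta\kappa p.\]
If $h\theta\leq p/2$, then $\rho(\cosh h\theta-1)\leq\frac12e^{-p/2}h^2\theta^2\leq\frac12\sigma^2\theta^2$, which suffices. If $h\theta>p/2$, then $y\theta\geq\max\{4P,8h\theta\}$, and again $\frac12e^{y\theta-P}\geq e^{h\theta}$. Lemma \ref{lem:test} yields, with $\beta=24K/\delta$,
\begin{equation}\label{eq:Q}
\frac{q(P)}P\leq\beta\,\frac{\bar q(p)}p,\qquad\text{where }\ \bar q(p)=e^p\int_0^{e^{-p}}\xi^*(u)\,du=\int_0^\infty q(p+u)e^{-u}\,du.
\end{equation}
Splitting the last integral at $u=p$ and using \eqref{eq:Q}, we get
\[\bar q(p)\leq q(2p)+\beta\,\bar q(p)\int_p^\infty(1+u/p)e^{-u}\,du.\]
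Thus $\bar q(p)\leq2q(2p)$ for large $p$, and \eqref{eq:Q} shows that $q(P)/P\leq4\beta q(p)/p$ whenever $P\geq p$ and $p$ is large.

The function $f=1+q$ is nondecreasing and bounded below by $1$. Hence there is a constant $\beta'$ such that $f(P)\leq\beta'(1+P/p)f(p)$ for all $P,p>0$. The function
\[F(P)=\tfrac12\inf_{p>0}(1+P/p)f(p)\]
is concave and nondecreasing, and $F\leq f\leq2\beta'F$. If $E$ is a standard exponential variable, then $f(E)$ has the law of $1+|\xi_1|$. The generalized inverse of $F$ is convex, so $\eta=rF(E)$, with an independent sign $r$, has log-concave tails. It satisfies (ii) with $\alpha=2\beta'$.
\end{proof}

\end{document}
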